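\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\renewcommand{\d}{\,\mathrm{d}}

\numberwithin{equation}{section}

\title[Uniqueness of the nematic state]{Onsager's model of hard rods: uniqueness of the nematic state above the instability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Onsager functional, nematic liquid crystal, uniqueness, nondegeneracy, odd symmetry, positive kernel}

\begin{document}

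\begin{abstract}
We consider Onsager's free energy for a suspension of thin hard rods in $\R^3$, with its original excluded volume kernel $\beta|x\times y|$. The isotropic state ceases to be a local minimizer at $\beta=32/\pi$. We prove that, for every $\beta\geq 32/\pi$, the functional has exactly one local minimizer up to rotations. This minimizer is nondegenerate, it depends analytically on $\beta$, and no other nonconstant critical point is stable. The corresponding classification was known for the quadratic kernel of Maier and Saupe, where the problem is finite dimensional.

The proof starts from the fact that a convex kernel becomes positive when it is restricted to functions that are odd with respect to a Simons cone. This gives a maximum principle for the linearized equation. We then write Onsager's operator as a composition of two random dilations, and use this formula to find an explicit supersolution.
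\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the local minimizers of the free energy
\begin{equation}
\label{Eq:Energy}
\fcal(\rho)=\int_{\Sph}\rho\log\rho\d x+\frac{\beta}{2}\int_{\Sph}\int_{\Sph}|x\times y|\,\rho(x)\rho(y)\d x\d y .
\end{equation}
Here $\mathrm{d}x$ is the uniform probability measure on the sphere and $\rho$ is a probability density. Onsager \cite{Onsager} introduced \eqref{Eq:Energy} in 1949 to explain why long hard rods align. The function $\rho$ describes their orientations, and $\beta>0$ is proportional to their concentration. The theory predicts that, once the \emph{isotropic state} $\rho\equiv1$ is unstable, the system has a single ordered equilibrium, determined up to the direction of its axis. This is the \emph{nematic state}. Our goal is to prove this prediction.

It is convenient to write
$$
\beta=\frac{32}{\pi}\,\kappa \qquad\text{and}\qquad K(t):=\frac{32}{\pi}\Big(1-\sqrt{1-t^2}\Big).
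$$
We use the same letter for a kernel and for its operator, $K\phi(x)=\int K(x\cdot y)\phi(y)\d y$. A \emph{critical point} of $\fcal$ is a positive continuous density $\rho=e^u$ such that
\begin{equation}
\label{Eq:EL}
u=\kappa K\rho+\text{constant}\quad\text{in }\Sph .
\end{equation}
It is \emph{stable} if the second variation
\begin{equation}
\label{Eq:Q}
Q_\rho(\phi):=\int_{\Sph}\frac{\phi^2}{\rho}\d x-\kappa\int_{\Sph}\phi\,K\phi\d x
\end{equation}
is nonnegative for all $\phi\in L^2(\Sph)$ with zero mean. Local minimizers are understood with respect to the $L^\infty$ distance, which gives the largest of the usual classes. They are stable critical points.

Let $L_{ij}:=x_j\partial_i-x_i\partial_j$ be the generators of rotations, and set
$$
s:=x_3^2\in[0,1].
$$
We call a critical point \emph{prolate} if it is a nonconstant and nondecreasing function of $s$. We call a prolate critical point \emph{strictly stable} if there is $\delta>0$ such that
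\begin{equation}
\label{Eq:Gap}
Q_\rho(\phi)\geq\delta\int\frac{\phi^2}{\rho}\quad\text{whenever}\quad \int\phi=\int\phi\,L_{31}u=\int\phi\,L_{32}u=0 .
\end{equation}
In this case $\rho$ is stable, and the only null directions of $Q_\rho$ are those that tilt the axis.

The following is our main result.

\begin{theorem}
\label{Th:Main}
Let $\beta\geq32/\pi$. Then $\fcal$ has exactly one prolate critical point $\rho_\beta$. Moreover:
\begin{enumerate}
\item[(i)] Every local minimizer of $\fcal$, and every nonconstant stable critical point, is a rotation of $\rho_\beta$. In particular, $\rho_\beta$ is a global minimizer.
\item[(ii)] $\rho_\beta$ is strictly stable.
\item[(iii)] The map $\beta\mapsto\rho_\beta\in C(\Sph)$ is real analytic in $[32/\pi,+\infty)$, and so is $\min\fcal$. If $\beta_2>\beta_1$, then $\rho_{\beta_2}/\rho_{\beta_1}$ is an increasing function of $s$.
\item[(iv)] If $\beta>32/\pi$, the iteration
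\begin{equation}
\label{Eq:Iteration}
\rho_{n+1}=e^{\kappa K\rho_n}\Big/\int_{\Sph}e^{\kappa K\rho_n}\d x
\end{equation}
converges uniformly to $\rho_\beta$ from every positive initial density that is a $C^1$ function of $s\in[0,1]$ with positive derivative.
\end{enumerate}
\end{theorem}

The constant $32/\pi$ cannot be lowered in (i). For $\beta$ slightly below it there are both isotropic and nonconstant local minimizers (see Remark~\ref{Remark:Sharp}).

The first step of the proof is a reduction to one variable.

\begin{proposition}
\label{Prop:Reduction}
Let $\beta>0$. After a rotation, every nonconstant stable critical point of $\fcal$ is prolate.
\end{proposition}

The question of axial symmetry was raised by Ball \cite{Ball}, who showed that it fails for general critical points. We include a proof of Proposition~\ref{Prop:Reduction} because we need it. However, symmetry gives no information on the number of states. The reduced problem is still a nonconvex variational problem in infinite dimensions, and it could have several ordered phases. The contribution of this paper is to rule this out. We do it by showing that, above the threshold, there are no unstable or degenerate prolate solutions at all. From now on, primes denote derivatives with respect to $s$.

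\begin{theorem}
\label{Th:Stability}
Let $\beta>0$ and let $\rho=e^u$ be a prolate critical point of $\fcal$.
\begin{enumerate}
\item[(i)] If $\beta\geq32/\pi$, then $u'(0)>7/2$.
\item[(ii)] If $u'(0)\geq7/2$, then $\rho$ is strictly stable.
\end{enumerate}
\end{theorem}

Let us describe the method. The kernel $K(x\cdot y)$ is not a monotone function of $|x-y|$, since it is largest both at $y=x$ and at $y=-x$. For this reason there is no maximum principle for functions that are odd with respect to a plane. Felipe-Navarro and Sanz-Perela \cite{FS} met a similar difficulty when studying integro-differential equations in $\R^{2m}$, for functions that are odd with respect to the Simons cone $\{|x'|=|x''|\}$. Their idea is to average the kernel over $O(m)\times O(m)$ before reflecting it. The resulting kernel is positive if the original one is a strictly \emph{convex} function of $|x-y|^2$. On the sphere this means convexity in $x\cdot y$, and Onsager's kernel has this property. So does the kernel $-\Delta K$. We use the idea of \cite{FS}, with $m=1$, for both of them. For $K$ it controls the perturbations that break the axial symmetry. For $-\Delta K$ it gives a maximum principle for the axially symmetric ones.

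With this maximum principle, stability follows from the existence of a strict supersolution. We show that $-(1-s)u'$ is one. The computation rests on the formula
\begin{equation}
\label{Eq:BetaIntro}
(Kf)'(s)=\E\, f'\big(X(1-(1-s)Y)\big),
\end{equation}
where $X$ and $Y$ are independent Beta variables. The problem is then reduced to four inequalities for explicit power series, which can be checked by hand.

We now comment on previous work. If $|x\times y|$ is replaced by the Maier--Saupe kernel $|x\times y|^2$, then $u$ is a quadratic polynomial and \eqref{Eq:EL} becomes a finite dimensional system. Its solutions were classified by Fatkullin and Slastikov \cite{FatkullinSlastikov} and by Liu, Zhang, and Zhang \cite{LiuZhangZhang}. For their stability, see \cite{WangZhangZhang,GuanWangZhao}. The estimate \eqref{Eq:Gap} for that model is an ingredient in the derivation of the Ericksen--Leslie equations in \cite{WangZhangZhang}. Onsager's kernel has also been studied for rods confined to a plane, see \cite{ChenLiWang,MunRosenzweig}.

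For the functional \eqref{Eq:Energy} itself, the closest results are those of Vollmer \cite{Vollmer}. She proved uniqueness for small $\beta$, found all the bifurcation points of the isotropic state, and described the transcritical bifurcation at $32/\pi$. That analysis is local, and it does not reach $\rho_\beta$, which is far from $\rho\equiv1$ already at the threshold. The classification of minimizers is discussed as an unsolved problem in \cite[Section~2.1]{Survey}. Numerical studies go back to Kayser and Ravech\'e \cite{KayserRaveche}, who computed the axially symmetric branches by an iterative scheme. More recently, Yin, Zhang, and Zhang \cite{YinZhangZhang} found many critical points without axial symmetry.

We do not count the nematic states for $\beta<32/\pi\approx10.19$. Numerically, they exist for $\beta$ larger than about $8.9$, and their uniqueness in this bistable range is left open. On the other hand, the nematic phase that coexists with the isotropic one is found numerically at $\beta\approx10.7$ (see \cite{VroegeLekkerkerker}). According to this value, Theorem~\ref{Th:Main} covers all the concentrations at which the pure nematic phase is the thermodynamic equilibrium. None of these numerical values is used in the proofs.

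The plan of the paper is the following. In Section~\ref{Sec:Operator} we establish the positivity properties of $K$ and formula \eqref{Eq:BetaIntro}. Section~\ref{Sec:Reduction} contains the proof of Proposition~\ref{Prop:Reduction}. In Section~\ref{Sec:Estimates} we obtain a priori estimates for prolate solutions, and in Section~\ref{Sec:Stability} we complete the proof of Theorem~\ref{Th:Stability}. Theorem~\ref{Th:Main} is proved in Section~\ref{Sec:Uniqueness}. The computations with power series are collected in Appendix~\ref{Sec:Appendix}.

\section{Onsager's operator on odd and on axially symmetric functions}
\label{Sec:Operator}

We will use the following facts from \cite[Section~2]{Ball}, which hold for every absolutely continuous kernel. The functional $\fcal$ attains its minimum, and every local minimizer is a critical point. The operator $K$ commutes with the $L_{ij}$ and maps $C^r(\Sph)$ into $C^{r+1}(\Sph)$ for all $r\geq0$; this map is bounded by the closed graph theorem. In particular, critical points are smooth. Since $K$ is even, they satisfy $\rho(-x)=\rho(x)$.

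By the binomial series,
\begin{equation}
\label{Eq:Taylor}
K(t)=\sum_{n\geq1}k_nt^{2n},\qquad k_1>k_2>\dots>0,\qquad \sum_{n\geq 1} k_n<+\infty .
\end{equation}
Since $\iint(x\cdot y)^{2n}\phi(x)\phi(y)=|\int x^{\otimes2n}\phi|^2$, the operator $K$ is positive semidefinite.

Recall also that a smooth function on $\Sph$ that depends only on $s$ is a smooth function of $s\in[0,1]$. Its $C^2([0,1])$ norm is controlled by its $C^4(\Sph)$ norm. Its integral over the sphere equals its integral with respect to $\mathrm{d}\mu:=\mathrm{d}s/(2\sqrt s)$.

\subsection{Positivity of the kernel on odd functions}

Let
$$
\ocal:=\{x\in\Sph\ :\ x_1,x_2,x_3>0\}.
$$
For $i\neq j$, we denote by $V_{ij}$ the space of functions in $L^2(\Sph)$ that are odd in $x_i$, odd in $x_j$, and even in the remaining variable. After a rotation of angle $\pi/4$ in the $(x_i,x_j)$ plane, these functions are doubly radial and odd with respect to the Simons cone of that plane. The next lemma is the case $m=1$ of the kernel inequality in \cite[Theorem~1.1]{FS}, adapted to the sphere.

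\begin{lemma}
\label{Lemma:OddKernel}
Let $k$ be strictly convex and integrable in $(-1,1)$. If $\phi\in V_{ij}$ is bounded, then $k\phi\in V_{ij}$ and
$$
k\phi(x)=\int_\ocal k_{ij}(x,y)\phi(y)\d y,\quad\text{with } k_{ij}(x,y)>0\text{ for all }x\neq y\text{ in }\ocal .
$$
\end{lemma}

\begin{proof}
Splitting the sphere into its eight octants, we obtain the formula with
$$
k_{ij}(x,y)=\sum_{\varepsilon\in\{\pm1\}^3}\varepsilon_i\varepsilon_j\,k(\varepsilon_1x_1y_1+\varepsilon_2x_2y_2+\varepsilon_3x_3y_3).
$$
Let $A=x_iy_i$, $B=x_jy_j$, and let $l$ be the third index. Then $k_{ij}$ is the sum over $r=\pm x_ly_l$ of
$$
k(r+A+B)+k(r-A-B)-k(r+A-B)-k(r-A+B).
$$
This is positive by strict convexity, since $|A-B|<A+B$.
\end{proof}

Given a critical point $\rho$, we consider the operator
$$
T\psi:=\kappa K(\rho\psi).
$$
It is compact, self-adjoint, and positive semidefinite in $L^2(\rho\d x)$. By \eqref{Eq:Q} and \eqref{Eq:EL},
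\begin{equation}
\label{Eq:T}
Q_\rho(\rho\psi)=\int\rho\,\psi\,(\psi-T\psi)\qquad\text{and}\qquad T(L_{ij}u)=L_{ij}u .
\end{equation}

\begin{remark}
\label{Remark:Perron}
If $\rho$ is even in each variable, then $T$ preserves $V_{ij}$ and has a positive kernel there. By the Perron--Frobenius theorem, the largest eigenvalue of $T$ in $V_{ij}$ is simple and has an eigenfunction that is positive in $\ocal$. By orthogonality, no other eigenvalue has such an eigenfunction.
\end{remark}

Applying Lemma~\ref{Lemma:OddKernel} to $-\Delta K$ we obtain the maximum principle for axially symmetric perturbations.

\begin{lemma}
\label{Lemma:MaxPrinciple}
Let $\phi$ be a smooth function of $s$ such that $\int_0^1\phi\d\mu=0$ and $\int_s^1\phi\d\mu\geq0$ for all $s\in[0,1]$. Then $(K\phi)'\geq0$.
\end{lemma}

\begin{proof}
Let $h$ solve $-\Delta h=\phi$ in $\Sph$. It is an even function of $z=x_3$, and
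$$
(1-z^2)\,h_z=\int_{z^2}^1\phi\d\mu\geq0\quad\text{for }0<z<1 .
$$
Hence $L_{31}h\in V_{13}$ is nonnegative in $\ocal$. We integrate by parts twice. There are no contributions from $y=\pm x$, since $K$ is bounded and $(1-t^2)K_t\to0$ as $t\to\pm1$. We get $K\phi=kh$, with
$$
k(t)=-\big((1-t^2)K_t\big)_t=\frac{32}{\pi}\left(\frac1{\sqrt{1-t^2}}-2\sqrt{1-t^2}\right).
$$
This kernel is integrable and strictly convex. By Lemma~\ref{Lemma:OddKernel},
$$
2x_1x_3(K\phi)'=L_{31}(kh)=k(L_{31}h)\geq0\quad\text{in }\ocal .\qedhere
$$
\end{proof}

\subsection{An expression for $K$ in the variable $s$}

Let $X$ and $Y$ be independent random variables in $(0,1)$, with densities
$$
\frac8\pi\sqrt{x(1-x)}\qquad\text{and}\qquad\frac2\pi\sqrt{\frac{1-y}{y}},
$$
respectively. With the notation $(a)_j=a(a+1)\cdots(a+j-1)$, their moments are
\begin{equation}
\label{Eq:Moments}
\E X^j=\frac{(3/2)_j}{(3)_j}\qquad\text{and}\qquad \E\,Y^i(1-Y)^l=\frac{(1/2)_i\,(3/2)_l}{(i+l+1)!}.
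\end{equation}
For $f\in C([0,1])$ we define
$$
\acal f(s):=\E f(Z_s),\qquad\text{where }Z_s:=X\big(1-(1-s)Y\big).
$$
Thus, $\acal$ is an average of dilations centered at the equator $s=0$, followed by an average of dilations centered at the pole $s=1$.

\begin{lemma}
\label{Lemma:Beta}
If $f\in C^1([0,1])$, then $Kf\in C^1([0,1])$ and $(Kf)'=\acal f'$.
\end{lemma}

\begin{proof}
By the density of polynomials in $C^1$, we may assume that $f=s^j$ with $j\geq1$. Let $h(s):=\int|x\times y|\,y_3^{2j}\d y$, and let $G$ be a standard Gaussian vector in $\R^3$. We use homogeneity and an orthonormal frame whose third vector is $x$. This shows that $h(s)$ is a constant multiple of
$$
\E\Big[\sqrt{G_1^2+G_2^2}\,\big(\sqrt s\,G_3+\sqrt{1-s}\,G_1\big)^{2j}\Big].
$$
Set $d_l:=(3/2)_l/l!$. In polar coordinates we find
$$
\E\Big[\sqrt{G_1^2+G_2^2}\,G_1^{2l}\Big]=\sqrt{\pi/2}\;d_l\,\E G_1^{2l}.
$$
Moreover, $\binom{2j}{2l}\E G_3^{2j-2l}\,\E G_1^{2l}=\binom jl\E G_3^{2j}$. Therefore,
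$$
h(s)=h(1)\sum_{l=0}^j\binom jl d_l\,s^{j-l}(1-s)^l,
$$
where
$$
h(1)=\int_0^1z^{2j}\sqrt{1-z^2}\d z=\frac\pi{16}\,\E X^{j-1}.
$$
By \eqref{Eq:Moments}, $d_{l+1}-d_l=\frac12\E(1-Y)^l$. Differentiating the Bernstein polynomial, we obtain
$$
-h'(s)=\frac j2\,h(1)\,\E\big(s+(1-s)(1-Y)\big)^{j-1}=\frac\pi{32}\,\E\big[jZ_s^{j-1}\big].
$$
Since $Kf=\text{constant}-\frac{32}{\pi}h$, the result follows.
\end{proof}

Integrating by parts against the densities of $X$ and $Y$, we get the following identities for $f\in C^1([0,1])$ and $t,s\in[0,1]$:
\begin{align}
\label{Eq:Parts1}
t\,\E\big[Xf'(tX)\big]&=\E\Big[\Big(\frac1{2(1-X)}-2\Big)f(tX)\Big],\\
\label{Eq:Parts2}
t\,\E\big[(1-X)f'(tX)\big]&=\E\Big[\Big(2-\frac1{2X}\Big)f(tX)\Big],\\
\label{Eq:Parts3}
(1-s)(\acal f)'(s)&=\E\Big[\Big(1-\frac1{2(1-Y)}\Big)f(Z_s)\Big].
\end{align}
The three weights on the right are integrable and monotone. We will combine this with Chebyshev's inequality in the following form. If $f$ and $\varphi$ are positive functions of a real random variable, and if $h$ and $f/\varphi$ are monotone in the same direction, then
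\begin{equation}
\label{Eq:Chebyshev}
\frac{\E[hf]}{\E f}\geq\frac{\E[h\varphi]}{\E\varphi}.
\end{equation}

The next lemma says that $\acal$ is totally positive of order two, in the sense of \cite{Karlin}.

\begin{lemma}
\label{Lemma:Ratio}
Let $f,\varphi\in C^1([0,1])$ be positive. If $f/\varphi$ is nondecreasing, then so is $\acal f/\acal\varphi$.
\end{lemma}

\begin{proof}
Let $F(t)=\E f(tX)$ and $\Phi(t)=\E\varphi(tX)$. By \eqref{Eq:Parts1} and \eqref{Eq:Chebyshev}, $F'/F\geq\Phi'/\Phi$. Hence $(F/\Phi)(1-(1-s)Y)$ is a nonincreasing function of $Y$, and so is the weight in \eqref{Eq:Parts3}. A second application of \eqref{Eq:Chebyshev} gives $(\acal f)'/\acal f\geq(\acal\varphi)'/\acal\varphi$ in $[0,1)$.
\end{proof}

\section{Reduction to prolate solutions}
\label{Sec:Reduction}

In this section we prove Proposition~\ref{Prop:Reduction}. In order to use Lemma~\ref{Lemma:OddKernel}, we first need three planes of symmetry. To find them we compare the equation for $\rho$ minus its reflection with the linearized equation, as Pacella and Weth \cite{PacellaWeth} did for semilinear problems. The test functions are products of a null direction with coordinates, a classical device in eigenvalue estimates.

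\begin{proof}[Proof of Proposition~\ref{Prop:Reduction}]
After a rotation, the matrix $M=\int x\otimes x\,\rho$ is diagonal, with $M_{11}\leq M_{22}\leq M_{33}$.

\medskip

\textbf{Step 1: $\rho$ is even in each variable.}
Let $\sigma$ be the reflection in a coordinate plane, and suppose that $g:=\rho-\rho\circ\sigma$ is not identically zero. Let $m$ and $w$ be the arithmetic and the logarithmic means of $\rho$ and $\rho\circ\sigma$. Both are invariant by $\sigma$, and $0<w\leq m$. By \eqref{Eq:EL},
$$
g/w=u-u\circ\sigma=\kappa Kg .
$$
That is, $g$ is in the kernel of the form $Q_w$, defined as in \eqref{Eq:Q}.

We claim that $Q_w(\phi)\geq0$ if $\phi$ has zero mean and is either even or odd with respect to $\sigma$. Set
$$
\widetilde\phi:=\frac{\phi\rho}{m}=\phi+\frac{\phi g}{2m}.
$$
The two summands have opposite parities and $K$ is positive semidefinite. Hence $\int\widetilde\phi K\widetilde\phi\geq\int\phi K\phi$. In addition, $\int\widetilde\phi^2/\rho=\int\phi^2/m\leq\int\phi^2/w$. It follows that $Q_w(\phi)\geq Q_\rho(\widetilde\phi)$. If $\phi$ is even, then $\widetilde\phi$ has zero mean and the claim follows from stability. If $\phi$ is odd, we first add to it a multiple of $g$ so that $\int\phi g/m=0$. This does not change $Q_w(\phi)$, and again $\widetilde\phi$ has zero mean. The claim is proved.

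Since $M$ is diagonal, $\int x\otimes x\,g=0$. Thus, the claim applies to each of the functions $x_ix_jg$. Using \eqref{Eq:Taylor}, we obtain
\begin{align*}
0\leq\sum_{i,j}Q_w(x_ix_jg)&=\kappa\iint\big(1-(x\cdot y)^2\big)K(x\cdot y)\,g(x)g(y)\d x\d y\\
&=\kappa\sum_{n\geq2}(k_n-k_{n-1})\Big|\int x^{\otimes2n}g\Big|^2 .
\end{align*}
Therefore all the moments of $g$ of even degree vanish. Since $g(-x)=g(x)$, we get $g\equiv0$, a contradiction.

\medskip

\textbf{Step 2: the sign of $L_{ij}u$.}
By Step 1, $L_{ij}u\in V_{ij}$. The functions in $V_{ij}$ have zero mean, and hence stability gives $0\leq T\leq1$ in this space. By \eqref{Eq:T} and Remark~\ref{Remark:Perron}, either $L_{ij}u\equiv0$ or $L_{ij}u$ has a strict sign in $\ocal$. Since
$$
\int x_ix_j\,\rho\,L_{ij}u=-\int\rho\,L_{ij}(x_ix_j)=M_{ii}-M_{jj},
$$
in all cases $L_{ij}u$ has in $\ocal$ the sign of $M_{ii}-M_{jj}$.

\medskip

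\textbf{Step 3: $M_{11}=M_{22}$.}
Suppose not, and write $L=L_{21}$ and $\chi=L_{31}u$. By Step 2, $L\rho$ and $\chi$ are positive in $\ocal$. The functions $\psi_n:=T^n(x_2x_3)\in V_{23}$ are also positive in $\ocal$. Since $0\leq T\leq1$ in $V_{23}$, they converge in $L^2$ to some $\psi_\infty$. Consider
$$
I_n:=\int\rho\chi\,L\psi_n=-\int\psi_n\,L(\rho\chi).
$$
This sequence converges, and $I_0=\int\rho\chi\,x_1x_3>0$. From $L\psi_{n+1}=\kappa K(\rho L\psi_n+\psi_nL\rho)$ and $T\chi=\chi$ we deduce
$$
I_{n+1}-I_n=\int\chi\,\psi_n\,L\rho>0,
$$
because the integrand is even in each variable. Letting $n\to\infty$ we find $\int\chi\psi_\infty L\rho=0$, and thus $\psi_\infty=0$. But then $I_n\to0$, which contradicts $I_n\geq I_0>0$.

By Step 2 we conclude that $L_{21}u\equiv0$ and that $L_{31}u\geq0$ in $\ocal$. Hence $\rho$ is a nondecreasing function of $s$.
\end{proof}

\section{A priori estimates for prolate solutions}
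\label{Sec:Estimates}

In this section and the next one, $\rho=e^u$ is any prolate critical point. We do not assume that it is stable. By Lemma~\ref{Lemma:Beta},
\begin{equation}
\label{Eq:Reduced}
u'(s)=\kappa\,\E\rho'(Z_s)\qquad\text{and}\qquad u''(s)=\kappa\,\E\big[XY\rho''(Z_s)\big].
\end{equation}

\begin{lemma}
\label{Lemma:Convex}
We have $u'>0$, $u''>0$, and $(1-s)u''\leq u'/2$ in $[0,1]$.
\end{lemma}

\begin{proof}
The law of $Z_s$ has full support in $[0,1]$, and $\rho'\geq0$ is not identically zero. Hence $u'>0$. Let $\ell$ be the minimum of $u''/u'$, attained at $s_0$. Then $\rho''=(u'+u''/u')\rho'>\ell\rho'$. If $\ell\leq0$, we get
$$
u''(s_0)>\ell\,\kappa\,\E\big[XY\rho'(Z_{s_0})\big]\geq\ell\,u'(s_0),
$$
a contradiction. The last inequality of the lemma follows from \eqref{Eq:Parts3}, since the weight there is at most $1/2$.
\end{proof}

We need a quantitative version of the convexity of $u$. It is obtained by sliding the family of barriers
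$$
\varphi_c(s):=(1-cs)^{-11},\qquad 0<c\leq7/20 .
$$
Their relevant properties are the following. They are proved in Appendix~\ref{Sec:Appendix}.

\begin{lemma}
\label{Lemma:Barriers}
Let $0<c\leq7/20$. Then:
\begin{enumerate}
\item[(a)] $(\acal\varphi_c)'/\acal\varphi_c>c/(1-cs)$ in $[0,1]$.
\item[(b)] $\acal\varphi_c(0)>\int_0^1(1-cs)^{-10}\d\mu$.
\item[(c)] If $c=7/20$, then $\E[(1-X)\varphi_c'(tX)]>\frac65\,\E\varphi_c(tX)$ for all $t\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proposition}
\label{Prop:Sliding}
Let $c_*:=\min\{u'(0)/10,\,7/20\}$. Then $\rho'/\varphi_{c_*}$ is nondecreasing in $[0,1]$.
\end{proposition}

\begin{proof}
Let $c$ be the largest number in $[0,c_*]$ such that
\begin{equation}
\label{Eq:Sliding}
\frac{u''}{u'}\geq\frac c{1-cs}\quad\text{in }[0,1].
\end{equation}
By Lemma~\ref{Lemma:Convex}, $c>0$. Integrating \eqref{Eq:Sliding} we get $u'\geq u'(0)/(1-cs)\geq10c/(1-cs)$. Hence
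$$
\frac{\rho''}{\rho'}=u'+\frac{u''}{u'}\geq\frac{11c}{1-cs}=\frac{\varphi_c'}{\varphi_c},
$$
that is, $\rho'/\varphi_c$ is nondecreasing. Recall that $u'=\kappa\acal\rho'$. By Lemmas~\ref{Lemma:Ratio} and \ref{Lemma:Barriers}(a), inequality \eqref{Eq:Sliding} is strict in the whole interval $[0,1]$. By the maximality of $c$, this is only possible if $c=c_*$.
\end{proof}

We can now show that weakly ordered prolate solutions exist only below the threshold.

\begin{proof}[Proof of Theorem~\ref{Th:Stability}(i)]
Assume that $a:=u'(0)\leq7/2$. We must show that $\kappa<1$. Let $c=a/10$ and $f=\rho'/\rho'(0)$. By Proposition~\ref{Prop:Sliding}, $f/\varphi_c$ is nondecreasing, and in particular $f\geq\varphi_c$.

Note that $\rho'=a\rho(0)f$. Equation \eqref{Eq:Reduced} at $s=0$ and the normalization $\int\rho\d\mu=1$ read
$$
1=\kappa\rho(0)\,\acal f(0)\qquad\text{and}\qquad 1=\rho(0)\Big(1+a\int_0^1f(t)(1-\sqrt t)\d t\Big).
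$$
Therefore,
\begin{equation}
\label{Eq:Kappa}
\kappa=\frac1{\acal f(0)}+a\,\frac{\int_0^1f(t)(1-\sqrt t)\d t}{\acal f(0)} .
\end{equation}
Now, $\acal f(0)=\int_0^1fp\d t$, where $p$ is the density of $X(1-Y)$:
\begin{align*}
p(t)&=\frac{16}{\pi^2}\int_t^1\sqrt{\frac{t(1-x)}{x(x-t)}}\d x\\
&=\frac{16}{\pi^2}(1-t)\int_0^1\sqrt{\frac{1-\tau}{\tau}}\,\sqrt{\frac t{t+(1-t)\tau}}\d\tau .
\end{align*}
The last integral increases with $t$, and hence $(1-\sqrt t)/p(t)$ is decreasing. By \eqref{Eq:Chebyshev}, the second term in \eqref{Eq:Kappa} does not decrease if we replace $f$ by $\varphi_c$. The same is true for the first term, since $f\geq\varphi_c$. Finally, $a\varphi_c$ is the derivative of $(1-cs)^{-10}$. Thus, by Lemma~\ref{Lemma:Barriers}(b),
$$
\kappa\leq\frac{\int_0^1(1-cs)^{-10}\d\mu}{\acal\varphi_c(0)}<1 .\qedhere
$$
\end{proof}

The last estimate of this section uses only that $u$ is convex and increasing.

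\begin{lemma}
\label{Lemma:Gamma}
The quantity $\gamma:=\int_0^1(1-s)\rho'\d\mu$ satisfies $\gamma<6/5$.
\end{lemma}

\begin{proof}
For $f\in C^1([0,1])$, let
\begin{equation}
\label{Eq:J}
J(f):=\frac65\int_0^1f\d\mu-\int_0^1(1-s)f'\d\mu .
\end{equation}
We have to show that $J(\rho)>0$. An integration by parts gives
$$
J(f)=\frac65f(0)+\int_0^1\big(f(s)-f(0)\big)\,\frac{7s-5}{10s}\d\mu .
$$
Choose $b>0$ so that $\rho(0)e^{bs}$ agrees with $\rho$ at $s=5/7$. By the convexity of $u$, we have $(\rho-\rho(0)e^{bs})(7s-5)\geq0$ in $[0,1]$. Hence $J(\rho)\geq\rho(0)J(e^{bs})$. This is positive by Lemma~\ref{Lemma:Exponential}.
\end{proof}

\section{A supersolution for the linearized equation}
\label{Sec:Stability}

Given $\psi\in C^1([0,1])$, we write $\overline\psi:=\int\psi\rho\d\mu$ and define
\begin{equation}
\label{Eq:Linearized}
\lcal\psi':=\big(T(\psi-\overline\psi)\big)'=\kappa\,\acal\big[\big(\rho\,(\psi-\overline\psi)\big)'\big].
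\end{equation}
The right-hand side depends only on $\psi'$, and $\lcal$ is a bounded operator in $C([0,1])$. If $\psi'\geq0$, then $\rho(\psi-\overline\psi)$ has zero mean and changes sign at most once, from negative to positive. By Lemma~\ref{Lemma:MaxPrinciple} and approximation,
\begin{equation}
\label{Eq:LPositive}
\lcal h\geq0\quad\text{for every nonnegative }h\in C([0,1]).
\end{equation}

Our supersolution is the variation of $u$ under dilations centered at the pole,
$$
\Psi(s):=-(1-s)u'(s).
$$
The reason for this choice is that these dilations commute with the average in $Y$. By Lemma~\ref{Lemma:Convex}, $\Psi'=u'-(1-s)u''\geq u'/2>0$.

\begin{proposition}
\label{Prop:Supersolution}
Assume that $u'(0)\geq7/2$. Then $\lcal\Psi'<\Psi'$ in $[0,1]$. As a consequence, $\lcal$ has norm $\theta<1$ in $C([0,1])$ with respect to the equivalent norm $\max|h|/\Psi'$.
\end{proposition}

\begin{proof}
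We have $\overline\Psi=-\gamma$, and thus
$$
\big(\rho(\Psi-\overline\Psi)\big)'=(1+\gamma)\rho'-(1-s)\rho''.
$$
Using \eqref{Eq:Reduced}, we get
\begin{align*}
\lcal\Psi'&=(1+\gamma)u'-\kappa\,\E\big[(1-Z_s)\rho''(Z_s)\big],\\
\Psi'&=u'-\kappa\,\E\big[(1-s)XY\rho''(Z_s)\big].
\end{align*}
Since $1-Z_s-(1-s)XY=1-X$, it follows that
\begin{equation}
\label{Eq:Commutator}
\Psi'-\lcal\Psi'=\kappa\,\E\big[(1-X)\rho''(Z_s)-\gamma\rho'(Z_s)\big].
\end{equation}

Let $c=7/20$. By Proposition~\ref{Prop:Sliding}, $\rho'/\varphi_c$ is nondecreasing. The weight in \eqref{Eq:Parts2} is increasing in $X$. Hence \eqref{Eq:Chebyshev}, Lemma~\ref{Lemma:Barriers}(c), and Lemma~\ref{Lemma:Gamma} give
$$
\frac{\E[(1-X)\rho''(tX)]}{\E\rho'(tX)}\geq\frac{\E[(1-X)\varphi_c'(tX)]}{\E\varphi_c(tX)}>\frac65>\gamma\quad\text{for }0<t\leq1 .
$$
We take $t=1-(1-s)Y$ and average in $Y$. This shows that \eqref{Eq:Commutator} is positive in $[0,1]$.

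Let $\theta:=\max\lcal\Psi'/\Psi'<1$. If $|h|\leq\Psi'$, then \eqref{Eq:LPositive} yields $|\lcal h|\leq\lcal\Psi'\leq\theta\Psi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Stability}(ii)]
We write $\phi=\rho\psi$ and use \eqref{Eq:T}. Let $T_0$ be the compression of $T$ to $\{\int\rho\psi=0\}$. Since $T_0$ is compact, it suffices to show that its eigenvalues are at most $1$, and that the eigenspace of $1$ is spanned by $L_{31}u$ and $L_{32}u$.

The operator $T_0$ vanishes on functions that are odd under $x\mapsto-x$, and it commutes with the rotations about the $x_3$-axis. We can therefore consider even functions with a fixed frequency $n\geq0$ in the azimuthal angle $\vartheta$. For $n\geq1$, the components in $\cos n\vartheta$ and in $\sin n\vartheta$ are preserved by $T_0$ and differ by a rotation, so it is enough to treat one of them.

$\bullet$ Let $n=0$. An eigenfunction $\psi$ with eigenvalue $\lambda\neq0$ is a smooth nonconstant function of $s$, and $\lcal\psi'=\lambda\psi'$. By Proposition~\ref{Prop:Supersolution}, $\lambda\leq\theta<1$.

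$\bullet$ Let $n$ be odd. The even functions of the form $f(x_3)\cos n\vartheta$ belong to $V_{13}$. In this space, $\chi:=L_{31}u=2x_1x_3u'$ is an eigenfunction with eigenvalue $1$, and it is positive in $\ocal$. By Remark~\ref{Remark:Perron}, this eigenvalue is simple and is the largest one.

$\bullet$ Let $n\geq2$ be even. The even functions of the form $f(x_3)\sin n\vartheta$ belong to $V_{12}$. By Lemma~\ref{Lemma:Convex}, the function
$$
\eta:=L_{32}\chi=2x_1x_2(u'+2su'')\in V_{12}
$$
is positive in $\ocal$. We apply $L_{32}$ to the identity $\chi=T\chi$ and use Lemma~\ref{Lemma:OddKernel}. This gives
$$
\eta-T\eta=\kappa K(\chi\,L_{32}\rho)>0\quad\text{in }\ocal .
$$
Testing this inequality with the positive eigenfunction of Remark~\ref{Remark:Perron}, we see that the largest eigenvalue of $T$ in $V_{12}$ is smaller than $1$.
\end{proof}

\section{Uniqueness of the nematic state}
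\label{Sec:Uniqueness}

In this section we prove the main theorem. By the previous results, every prolate solution is an attracting fixed point of the iteration \eqref{Eq:Iteration}. We will see that their basins of attraction cover a connected set, and therefore there is only one.

For $g\in C([0,1])$, let $\rho_g$ be the probability density with $(\log\rho_g)'=g$, and set
$$
\ncal(g):=\kappa\,\acal(g\rho_g).
$$
This is a real analytic map of $(\kappa,g)$ with values in $C([0,1])$. By Lemma~\ref{Lemma:Beta}, the iteration \eqref{Eq:Iteration} is $g_{n+1}=\ncal(g_n)$, with $\rho_n=\rho_{g_n}$. The nonnegative fixed points of $\ncal$ are $g=0$ and the functions $u'$ with $e^u$ prolate. At the latter, the differential of $\ncal$ is the operator $\lcal$ in \eqref{Eq:Linearized}. If $\kappa\geq1$, this differential is a strict contraction in a suitable norm, by Theorem~\ref{Th:Stability}(i) and Proposition~\ref{Prop:Supersolution}.

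\begin{proof}[Proof of Theorem~\ref{Th:Main}]
\textbf{Step 1: the case $\kappa>1$.}
Let $U$ be the set of positive functions in $C([0,1])$. It is open and convex. It is also invariant by $\ncal$, since
\begin{equation}
\label{Eq:Minimum}
\min\ncal(g)\geq\kappa\,(\min\rho_g)(\min g)\quad\text{for }g\in U .
\end{equation}
Take $g_0\in U$. Since $K$ is bounded, the functions $\log\rho_n$ are uniformly bounded. By the smoothing property of $K$, they are bounded in $C^4(\Sph)$ for $n\geq5$. Hence $\{g_n\}$ is precompact in $C([0,1])$.

A direct computation from \eqref{Eq:Iteration} gives
$$
\fcal(\rho_n)-\fcal(\rho_{n+1})=\int\rho_n\log\frac{\rho_n}{\rho_{n+1}}+\frac\kappa2\int(\rho_{n+1}-\rho_n)K(\rho_{n+1}-\rho_n).
$$
Both terms are nonnegative and $\fcal\geq0$. Thus the relative entropy on the right tends to zero. It follows that every limit point of $\{g_n\}$ is a nonnegative fixed point of $\ncal$.

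The sequence $g_n$ cannot converge to $0$. Otherwise $\rho_n\to1$ uniformly, and by \eqref{Eq:Minimum} the positive numbers $\min g_n$ would eventually increase. Hence some limit point is a prolate solution. Since this fixed point is attracting, the whole sequence converges to it.

We have shown that $U$ is the union of the basins of attraction in $U$ of the prolate solutions. These basins are open and pairwise disjoint. Each of them is nonempty, since it contains its fixed point. As $U$ is connected, there is exactly one prolate solution. This also proves (iv).

\medskip

\textbf{Step 2: the isotropic state.}
Let $P=(3s-1)/2$. By Lemma~\ref{Lemma:Beta}, $KP-P$ is constant, and this constant is zero because both functions have zero mean. Since $\int P^2=1/5$ and $\int P^3=2/35$, we have
\begin{equation}
\label{Eq:Isotropic}
\fcal(1+\varepsilon P)-\fcal(1)=\frac{1-\kappa}{10}\,\varepsilon^2-\frac{\varepsilon^3}{105}+O(\varepsilon^4).
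\end{equation}
Thus $\rho\equiv1$ is not a local minimizer when $\kappa\geq1$.

\medskip

\textbf{Step 3: the case $\kappa=1$.}
By Step 2 and Proposition~\ref{Prop:Reduction}, a rotation of any global minimizer is prolate. Suppose that there were two prolate solutions. The operator $I-\lcal$ is invertible at both. By the implicit function theorem, they would persist as two different fixed points in $U$ for $\kappa>1$ close to $1$. This contradicts Step 1.

\medskip

\textbf{Step 4: conclusion.}
Statement (i) follows from Step 2, Proposition~\ref{Prop:Reduction}, and the uniqueness of the prolate solution. Statement (ii) follows from Theorem~\ref{Th:Stability}. The analyticity in (iii) is a consequence of uniqueness and of the analytic implicit function theorem. Finally, we differentiate $u'=\ncal(u')$ with respect to $\kappa$ and use \eqref{Eq:LPositive} to get
$$
\partial_\kappa u'=\frac1\kappa\sum_{n\geq0}\lcal^nu'>0 .
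$$
This gives the monotonicity in (iii).
\end{proof}

\begin{remark}
\label{Remark:Sharp}
Comparing leading coefficients in Lemma~\ref{Lemma:Beta}, we see that the eigenvalue of $K$ on the spherical harmonics of degree $2j\geq2$ is $\E(XY)^{j-1}\leq1$. On those of odd degree it is zero. Hence $\rho\equiv1$ is a local minimizer for every $\kappa<1$. On the other hand, by \eqref{Eq:Isotropic} it is not a global minimizer if $\kappa$ is close enough to $1$. Thus the local minimizer is not unique immediately below the threshold, in agreement with the transcritical bifurcation found in \cite{Vollmer}.
\end{remark}

\appendix

\section{Some computations with power series}
\label{Sec:Appendix}

In this appendix we prove Lemma~\ref{Lemma:Barriers} and the inequality for exponentials used in Lemma~\ref{Lemma:Gamma}. We write
$$
\varphi_c=\sum_{j\geq0}b_js^j,\qquad \xi_j:=\E X^j,\qquad \zeta_j:=\E\big(X(1-Y)\big)^j .
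$$
Then $b_0=\xi_0=\zeta_0=1$ and
$$
\frac{b_{j+1}}{b_j}=c\,\frac{j+11}{j+1},\qquad \frac{\xi_{j+1}}{\xi_j}=\frac{j+3/2}{j+3},\qquad \frac{\zeta_{j+1}}{\zeta_j}=\frac{(j+3/2)^2}{(j+2)(j+3)} .
$$
For $c=7/20$ these recursions give the following values, truncated to three decimals.
\begin{center}
\small
\begin{tabular}{c|ccccccccc}
$j$&1&2&3&4&5&6&7&8&9\\ \hline
$b_j$&3.850&8.085&12.262&15.021&15.772&14.720&12.512&9.853&7.280\\
$b_j\xi_j$&1.925&2.526&2.682&2.464&2.033&1.541&1.092&0.731&0.466\\
$b_j\zeta_j$&1.443&1.579&1.466&1.212&0.917&&&&
\end{tabular}
\end{center}

\begin{proof}[Proof of Lemma~\ref{Lemma:Barriers}]
$(a)$ Write $\acal\varphi_c=\sum_i\alpha_is^i$. We will show that $\alpha_{i+1}>c\,\alpha_i$ for all $i\geq0$. This implies that $(1-cs)\acal\varphi_c$ has positive derivative in $[0,1]$, which is the claim.

Let $d_l=(3/2)_l/l!$ and $r_j=b_j\xi_j/(j+1)$. Expanding $(1-Y+sY)^j$ and using \eqref{Eq:Moments}, we get
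$$
\alpha_i=\frac{(1/2)_i}{i!}\sum_{l\geq0}d_l\,r_{i+l}.
$$
We have $r_{j+1}=c\,q_jr_j$, where
$$
q_j:=\frac{(j+11)(j+3/2)}{(j+2)(j+3)}=1+\frac{12}{j+3}-\frac{9/2}{j+2}.
$$
The sequence $q_j$ is decreasing, and it satisfies
\begin{equation}
\label{Eq:qBounds}
1+\frac7{j+4}\leq q_j\leq1+\frac{15/2}{j+2}.
\end{equation}
Fix $i$, and let $\langle\cdot\rangle$ denote the average in $l$ with weights $w_l=d_lr_{i+l}$. Then
$$
\frac{\alpha_{i+1}}{c\,\alpha_i}=\frac{2i+1}{2i+2}\,\langle q_{i+l}\rangle .
$$

Assume first that $i\geq1$. By \eqref{Eq:qBounds},
$$
(l+1)w_{l+1}=c\,(l+3/2)\,q_{i+l}\,w_l\leq c\,(l+9)\,w_l .
$$
Summing in $l$ we find $\langle l\rangle\leq9c/(1-c)<5$. By \eqref{Eq:qBounds} and Jensen's inequality,
$$
\langle q_{i+l}\rangle\geq1+\frac7{i+9}>1+\frac1{2i+1},
$$
as desired.

Let now $i=0$. Since $q_l$ is decreasing and $w_l$ is proportional to $c^l$, the average $\langle q_l\rangle$ is nonincreasing in $c$, by \eqref{Eq:Chebyshev}. Hence we may assume that $c=7/20$. Using that $d_jr_j=b_j\zeta_j$ and $d_{j-1}/d_j=2j/(2j+1)$, we obtain
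$$
20\,(\alpha_1-c\,\alpha_0)=\sum_{j\geq0}b_j\zeta_j\,\frac{6j-7}{2j+1}.
$$
Only the terms with $j=0,1$ are negative, and their sum is larger than $-7.49$. By the table, the terms with $2\leq j\leq5$ add up to more than $8.08$.

\medskip

$(b)$ The difference between the two sides is $\sum_{j\geq1}\delta_jb_j$, where
$$
\delta_j:=\zeta_j-\frac{10}{(j+10)(2j+1)} .
$$
We have
$$
\delta_1>0.0719,\qquad\delta_2>0.0286,\qquad\delta_3>0.0097,\qquad\delta_4>0.0013 .
$$
The sequence $(j+1)(j+2)\zeta_j$ is increasing, and it exceeds $2.4$ at $j=4$. Hence, for $j\geq5$,
\begin{align*}
-\delta_j&\leq\frac{5.2j^2-20.4j-4}{(2j+1)(j+1)(j+2)(j+10)}\\
&\leq5.2\cdot\frac j{2j+1}\cdot\frac{j-3.9}{(j+1)(j+2)}\cdot\frac1{j+10}\leq\frac{5.2}{2\cdot21\cdot15}<\frac1{120}.
\end{align*}
Here we have used that $(j+1)(j+2)-21(j-3.9)=(j-9)^2+2.9>0$. It is therefore enough to prove that
$$
\sum_{j=1}^4\delta_jb_j>\frac1{120}\sum_{j\geq5}b_j .
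$$
After dividing by $c^4$, the left-hand side decreases with $c$ and the right-hand side increases. Thus we may assume that $c=7/20$. In this case the left-hand side is larger than $0.64$. Since $\sum_{j\geq0}b_j=(20/13)^{11}<114.3$ and $\sum_{j=0}^4b_j>40.2$, the right-hand side is smaller than $74.1/120<0.62$.

\medskip

$(c)$ From the recursions we get
$$
\frac{\E[(1-X)\varphi_c'(tX)]}{\E\varphi_c(tX)}=\frac{3c}2\,\frac{\sum_j\frac{j+11}{j+3}\,b_j\xi_jt^j}{\sum_jb_j\xi_jt^j}.
$$
Since $(j+11)/(j+3)$ is decreasing, this quotient is nonincreasing in $t$, by \eqref{Eq:Chebyshev}. Hence it suffices to consider $t=1$. We have $\E[(1-X)jX^{j-1}]=3j\,\xi_j/(2j+1)$, and therefore
$$
\E[(1-X)\varphi_c'(X)]-\frac65\,\E\varphi_c(X)=\frac35\sum_{j\geq0}b_j\xi_j\,\frac{j-2}{2j+1}.
$$
In the last sum only the terms with $j=0,1$ are negative, and they add up to more than $-2.65$. By the table, the terms with $3\leq j\leq9$ add up to more than $2.75$.
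\end{proof}

\begin{lemma}
\label{Lemma:Exponential}
Let $J$ be defined by \eqref{Eq:J}. Then $J(e^{bs})>0$ for every $b\geq0$.
\end{lemma}

\begin{proof}
Since $J(s^j)=\frac25\,(j-3)/(4j^2-1)$, discarding the terms with $j\geq7$ we obtain
$$
\frac52J(e^{bs})\geq3-\frac{2b}3-\frac{b^2}{30}+\frac{b^4}{1512}+\frac{b^5}{5940}+\frac{b^6}{34320}.
$$
With $b=9y/2$, the right-hand side is at least
$$
3-3y-0.675\,y^2+0.27\,y^4+0.31\,y^5+0.24\,y^6 .
$$
Let $h=y-1$. For $y\geq0$ and $n\geq2$ we have
$$
y^n=1+nh+h^2\sum_{i=0}^{n-2}(n-1-i)\,y^i\geq1+nh+(n-1)h^2 .
$$
Using this for $n=4,5,6$, we conclude that
$$
\frac52J(e^{bs})\geq0.145-0.28\,h+2.575\,h^2 .
$$
This quadratic has negative discriminant, and hence it is positive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} J.~M. Ball, \emph{Axisymmetry of critical points for the Onsager functional}, Philos. Trans. Roy. Soc. A \textbf{379} (2021), arXiv:2008.04009.

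\bibitem{ChenLiWang} W.~Chen, C.~Li, and G.~Wang, \emph{On the stationary solutions of the 2D Doi--Onsager model}, Nonlinear Anal. \textbf{73} (2010).

\bibitem{FatkullinSlastikov} I.~Fatkullin and V.~Slastikov, \emph{Critical points of the Onsager functional on a sphere}, Nonlinearity \textbf{18} (2005).

\bibitem{FS} J.-C. Felipe-Navarro and T.~Sanz-Perela, \emph{Semilinear integro-differential equations, I: odd solutions with respect to the Simons cone}, J. Funct. Anal. \textbf{278} (2020).

\bibitem{GuanWangZhao} S.~Guan, W.~Wang, and Q.~Zhao, \emph{On stability of critical points for the high dimensional Onsager functional with Maier--Saupe potential}, arXiv:2311.07860.

\bibitem{Karlin} S.~Karlin, \emph{Total positivity, Vol.~I}, Stanford University Press, 1968.

\bibitem{KayserRaveche} R.~F. Kayser and H.~J. Ravech\'e, \emph{Bifurcation in Onsager's model of the isotropic-nematic transition}, Phys. Rev. A \textbf{17} (1978).

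\bibitem{LiuZhangZhang} H.~Liu, H.~Zhang, and P.~Zhang, \emph{Axial symmetry and classification of stationary solutions of Doi--Onsager equation on the sphere with Maier--Saupe potential}, Commun. Math. Sci. \textbf{3} (2005).

\bibitem{MunRosenzweig} K.~Mun and M.~Rosenzweig, \emph{Phase transitions in Doi--Onsager, Noisy Transformer, and other multimodal models}, arXiv:2604.16288.

\bibitem{Onsager} L.~Onsager, \emph{The effects of shape on the interaction of colloidal particles}, Ann. New York Acad. Sci. \textbf{51} (1949).

\bibitem{PacellaWeth} F.~Pacella and T.~Weth, \emph{Symmetry of solutions to semilinear elliptic equations via Morse index}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem{Vollmer} M.~A.~C. Vollmer, \emph{Critical points and bifurcations of the three-dimensional Onsager model for liquid crystals}, Arch. Ration. Mech. Anal. \textbf{226} (2017), arXiv:1509.02469.

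\bibitem{VroegeLekkerkerker} G.~J. Vroege and H.~N.~W. Lekkerkerker, \emph{Phase transitions in lyotropic colloidal and polymer liquid crystals}, Rep. Prog. Phys. \textbf{55} (1992).

\bibitem{Survey} W.~Wang, L.~Zhang, and P.~Zhang, \emph{Modelling and computation of liquid crystals}, Acta Numer. \textbf{30} (2021), arXiv:2104.02250.

\bibitem{WangZhangZhang} W.~Wang, P.~Zhang, and Z.~Zhang, \emph{The small Deborah number limit of the Doi--Onsager equation to the Ericksen--Leslie equation}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem{YinZhangZhang} J.~Yin, L.~Zhang, and P.~Zhang, \emph{Solution landscape of the Onsager model identifies non-axisymmetric critical points}, Phys. D \textbf{430} (2022), arXiv:2104.09766.

\end{thebibliography}

\end{document}
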